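\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\B{\mathbb{B}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Ocal{\mathcal{O}}
\newcommand\Ecal{\mathcal{E}}
\newcommand\ggot{\mathfrak{g}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Id{\mathrm{Id}}

\begin{document}

\title[Complete complex hypersurfaces]{Complete complex hypersurfaces with prescribed topology or complex structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32H02; secondary 32E30, 32M17, 32Q28}
\keywords{Complete complex hypersurface; Yang problem; analytic polyhedron}

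\begin{abstract}
We show that every closed complex submanifold of $\C^n$ of positive dimension and codimension is diffeomorphic to a complete closed complex submanifold of the unit ball $\B^n$. In particular, $\B^n$ contains a complete closed complex hypersurface diffeomorphic to $\R^{2n-2}$. We also show that every analytic polyhedron in $\C^k$, for instance the polydisc, is biholomorphic to a complete bounded embedded complex hypersurface in $\C^{k+1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a complex manifold with a Riemannian metric $\ggot$. A holomorphic embedding $F:Y\to Z$ is \emph{$\ggot$-complete} if $F\circ\gamma$ has infinite length whenever the path $\gamma:[0,1)\to Y$ leaves every compact subset of $Y$. When no metric is mentioned, the Euclidean one is meant.

In 1977 Yang \cite{Yang} asked whether $\C^n$ has bounded complete complex submanifolds. Jones \cite{Jones} found complex discs with these properties. Since then, the main question has been which manifolds occur; see Alarc\'on's survey \cite{Survey}. For curves much is known. Alarc\'on and Forstneri\v c \cite{AF13} realized every bordered Riemann surface by an immersion in $\C^2$, and uniform approximation by such immersions was obtained in \cite{ADFL}. Embedded examples in $\C^2$ are due to Alarc\'on and L\'opez \cite{AL16}, and Alarc\'on and Globevnik \cite{AG} showed that complete closed curves in $\B^2$ can have any topology.

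In higher dimensions, Globevnik \cite{Glob} constructed complete closed complex hypersurfaces in the ball $\B^n$. Alarc\'on, Globevnik, and L\'opez \cite{AGL} obtained examples biholomorphic to a Runge domain in a given closed hypersurface of $\C^n$. Alarc\'on and Forstneri\v c extended their method to foliations \cite{AF20} and to Stein manifolds with the density property \cite{AF}. The Runge domain is produced by the construction, and in dimension $>1$ it may have complicated topology even if the given hypersurface is a hyperplane. The complex structure has been prescribed in high codimension: Drinovec Drnov\v sek \cite{DD} embedded every strongly pseudoconvex domain properly and completely in a ball of large dimension.

The model problem for hypersurfaces asks for a complete proper holomorphic embedding $\B^k\hookrightarrow\B^{k+1}$ with $k\ge2$; see \cite[Question 13.2]{Glob} and \cite[Problem 2]{Survey}. We do not settle this problem. We keep the codimension and prove two results in all dimensions. The first prescribes the diffeomorphism type of a closed submanifold of the ball. The second prescribes the complex structure of a bounded hypersurface.

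\begin{theorem}\label{th:top}
Let $\ggot$ be a Riemannian metric on $\B^n$, and let $Y$ be a closed complex submanifold of $\C^n$ with $1\le\dim Y<n$. There are a Runge domain $Y'\subset Y$ diffeomorphic to $Y$ and a $\ggot$-complete proper holomorphic embedding $Y'\hookrightarrow\B^n$.
\end{theorem}

The topology of $Y$ may be infinite. Taking a hyperplane, or using the embedding theorem of Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Sch}, we obtain the following.

\begin{corollary}
For every $n>1$ the ball $\B^n$ contains a complete closed complex hypersurface diffeomorphic to $\R^{2n-2}$. Every Stein manifold of dimension $k\ge2$ is diffeomorphic to a complete closed complex submanifold of the ball of dimension $[3k/2]+1$.
\end{corollary}

Theorem \ref{th:top} is a special case of the next result, which also applies to foliations.

\begin{theorem}\label{th:fol}
Let $\ggot$ be a Riemannian metric on $\B^n$ $(n>1)$ and $f:\C^n\to\C^q$ a nonconstant holomorphic map. Let $Y_1,Y_2,\ldots$ be closed complex submanifolds of $\C^n$, each contained in a fibre of $f$. There are a Runge domain $\Omega\subset\C^n$ and a biholomorphic map $\Phi:\Omega\to\B^n$ such that
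\begin{enumerate}[\rm (a)]
\item $f\circ\Phi^{-1}$ is unbounded on every divergent path of finite $\ggot$-length in $\B^n$, and
\item $Y_i\cap\Omega$ is diffeomorphic to $Y_i$ for every $i$.
\end{enumerate}
\end{theorem}

If $f$ is a linear projection, this gives a nonsingular holomorphic foliation of $\B^n$, of any dimension $1\le k<n$, whose leaves are all closed and complete and in which the leaves diffeomorphic to $\R^{2k}$ are dense. Part (a) comes from the method of \cite{AGL,AF20,AF}, and part (b) is new. To prove it we add a holomorphic version of engulfing (cf.\ Stallings \cite{Sta}). The handles that cancel the unwanted topology are totally real discs of dimension less than $n$, and automorphisms of $\C^n$ can pull such discs into the ball. See Section \ref{sec:top}.

We now turn to the complex structure.

\begin{definition}
Let $h_1,\ldots,h_m$ be holomorphic functions on a Stein manifold $X$ such that $\Pi=\{x\in X:\max_i|h_i(x)|\le1\}$ is compact. The open set $P=\{x\in X:\max_i|h_i(x)|<1\}$ is an \emph{analytic polyhedron}, and $\Pi$ is the associated \emph{closed polyhedron}. When $X$ is open in $\C^k$, we speak of a polyhedron in $\C^k$.
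\end{definition}

No regularity is assumed. Polydiscs are examples, and every Stein manifold is an increasing union of analytic polyhedra.

\begin{theorem}\label{th:poly}
Every analytic polyhedron in $\C^k$ admits a complete holomorphic embedding into $\C^{k+1}$ with bounded image.
\end{theorem}

Products of the discs in \cite{AGL} realize the polydisc $\D^k$ in $\C^{2k}$, and Theorem \ref{th:poly} lowers this to the least possible dimension. One cannot require the image to be closed in the ball, since for $k>1$ the polydisc has no proper holomorphic map to a ball. Theorem \ref{th:poly} follows by applying the next result to the map $z\mapsto(z,0)$.

\begin{theorem}\label{th:approx}
Let $P$ be an analytic polyhedron of dimension $k$, and let $Z$ be a complex manifold of dimension $k+1$ with a Riemannian metric $\ggot$. Let $F$ be a holomorphic embedding of a neighbourhood of $\Pi$ into $Z$ with trivial normal bundle. Then $F$ is a uniform limit on $\Pi$ of continuous injective maps $\Pi\to Z$ that are $\ggot$-complete holomorphic embeddings on $P$.
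\end{theorem}

This is proved in Section \ref{sec:poly}. The proof works with the Levi flat faces $\{|h_i|=1\}$, which is why it does not apply to the ball.

\section{Proofs of Theorems \ref{th:top} and \ref{th:fol}}\label{sec:top}

We write $\B=\B^n$. Completeness will come from labyrinths, introduced by Globevnik \cite{Glob} and developed in \cite{AGL,CK,AF}. We need them in the following form.

\begin{lemma}\label{lem:lab}
Let $K\subset\C^n$ $(n>1)$ be a compact polynomially convex set, $W$ an open neighbourhood of $K$, $E\subset\C^n$ a closed set with unbounded complement, and $M>0$. There is a compact set $\Gamma\subset W\setminus K$ such that
\begin{enumerate}[\rm (a)]
\item every path in $\C^n\setminus\Gamma$ from $K$ to $\C^n\setminus W$ has length at least $M$, and
\item there are automorphisms $\Theta\in\Aut(\C^n)$, arbitrarily close to the identity on $K$, with $\Theta(E)\cap\Gamma=\varnothing$.
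\end{enumerate}
\end{lemma}

\begin{proof}
In \cite[Lemma 3.2]{AF} this is proved with $\C^n$ replaced by a closed submanifold $X\subset\C^N$ with the density property and any Riemannian metric, for $K=X\cap r\overline\B{}^N$ and $W=X\cap s\B^N$ with $r<s$. Choose $r<s$ with $K\subset r\B$. Choose polynomials $Q_1,\ldots,Q_l$ with $\max|Q_i|<1$ on $K$ and $\max|Q_i|>1$ on $s\overline\B\setminus W$. After raising them to a high power we have
\[
K\subset\{|z|^2+|Q|^2\le r^2\}\subset\{|z|^2+|Q|^2\le s^2\}\subset W.
\]
Apply the cited lemma to the graph $X\cong\C^n$ of $Q$, with the Euclidean metric of $\C^n$.
\end{proof}

The next result is due to Kutzschebauch and Wold \cite{KW}. It combines their perturbation theorem for families of totally real manifolds, which extends \cite{LW} and makes the sets $K\cup f_t(\Delta)$ polynomially convex, with their approximation theorem for such isotopies, which extends \cite{FL}.

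\begin{proposition}\label{prop:KW}
Let $K\subset\C^n$ be compact, and let $\Delta\subset\C^n$ be a smooth compact totally real submanifold, possibly with boundary, of dimension less than $n$. Assume that $K$ and $K\cup\Delta$ are polynomially convex. Let $f_t:\Delta\to\C^n$ $(0\le t\le1)$ be a smooth isotopy of totally real embeddings starting at the inclusion. Assume that there is a neighbourhood $U$ of $K$ such that $f_t=\Id$ on $\Delta\cap U$ and $f_t(\Delta\setminus U)\cap U=\varnothing$ for all $t$. Then the map equal to $\Id$ on $K$ and to $f_1$ on $\Delta$ is a uniform limit of automorphisms of $\C^n$.
\end{proposition}

\begin{lemma}\label{lem:pull}
Let $K$ and $\Delta$ be as in Proposition \ref{prop:KW}, with $K\subset s\B$. There are automorphisms of $\C^n$, arbitrarily close to the identity on $K$, that map $\Delta$ into $s\B$.
\end{lemma}

\begin{proof}
Pick $r_0<r_1<r_2<s$ with $K\subset r_0\B$. Let $g_t$ be a radial diffeotopy of $\C^n$, fixed on $r_2\overline\B$, with $g_0=\Id$ and $g_1(\Delta)\subset s\B$. View $dg_t$ as a real bundle monomorphism $T\Delta\to\Delta\times\C^n$. The family $dg_{(1-u)t}$, $0\le u\le 1$, deforms it through monomorphisms to the totally real one $dg_0$. This deformation is constant for $t=0$ and over $\Delta\cap r_2\B$.

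These are the hypotheses of Gromov's h-principle for totally real embeddings, in its parametric, relative and $C^0$-dense form; see \cite[\S2.4.5]{Gro} or \cite[\S19.4]{EM}. It yields an isotopy $f_t$ of totally real embeddings, arbitrarily $C^0$-close to $g_t|_\Delta$, which equals the inclusion for $t=0$ and on $\Delta\cap r_1\overline\B$. Apply Proposition \ref{prop:KW} with $U=r_0\B$.
\end{proof}

We also use Eliashberg's theorem on strongly pseudoconvex handlebodies \cite{Eli}; see \cite[Chapters 8 and 10]{CE}.

\begin{proposition}\label{prop:handle}
Let $\rho$ be a strongly plurisubharmonic exhaustion function on a Stein manifold $Y$. Let $b<b'$ be regular values such that $\{b<\rho<b'\}$ contains exactly one critical point, and assume that it is nondegenerate. Let $\Delta\subset\{\rho\ge b\}$ be its stable disc for the gradient of $\rho$ in the metric $dd^c\rho$. Then $\Delta$ is totally real. For every neighbourhood $U$ of $\{\rho\le b\}\cup\Delta$ there are a strongly plurisubharmonic exhaustion function $\tilde\rho$, a function $\chi$ with $\chi'>0$, and a number $\tilde b<\chi(b')$ such that
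\begin{enumerate}[\rm (a)]
\item $\tilde\rho=\chi\circ\rho$ on $\{\rho\ge b'\}$, and $\tilde\rho<\chi(b')$ elsewhere,
\item $\{\rho\le b\}\cup\Delta\subset\{\tilde\rho<\tilde b\}$ and $\{\tilde\rho\le\tilde b\}\subset U$, and
\item $\tilde\rho$ has no critical values in $[\tilde b,\chi(b')]$.
\end{enumerate}
\end{proposition}

Since $U$ is arbitrary, (b) shows that $\{\rho\le b\}\cup\Delta$ is $\Ocal(Y)$-convex. We can now prove the engulfing lemma.

\begin{lemma}\label{lem:engulf}
Let $Y\subset\C^n$ be a closed complex submanifold of dimension less than $n$, let $C\subset Y$ be compact, and let $0<r<s$. There are an automorphism $\Theta\in\Aut(\C^n)$, as close to the identity on $r\overline\B$ as desired, and a diffeomorphism $\sigma$ of $Y$, equal to the identity on $Y\cap r\overline\B$, such that $\Theta(\sigma(C))\subset s\B$.
\end{lemma}

\begin{proof}
Set $B=r\overline\B$. If $A\subset Y$ is a compact $\Ocal(Y)$-convex set containing $Y\cap B$, then $B\cup A$ is polynomially convex. Indeed, let $z\notin B\cup Y$. Take an entire function $v$ with $v|_Y=0$ and $v(z)\neq0$, and a polynomial $p$ with $|p(z)|>\max_B|p|$. Then $vp^l$ separates $z$ from $B\cup A$ for large $l$. So the hull lies in $B\cup Y$, and the local maximum principle shows that its part outside $B$ lies in $A$.

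Consider data consisting of $\Theta\in\Aut(\C^n)$, a strongly plurisubharmonic exhaustion function $\rho$ on $Y$, and regular values $b<b^*$, such that
\begin{equation}\label{eq:data}
Y\cap B\subset\{\rho<b\},\qquad \Theta\big(B\cup\{\rho\le b\}\big)\subset s\B,\qquad C\subset\{\rho<b^*\}.
\end{equation}
We also require the critical points in $\{b<\rho<b^*\}$ to be nondegenerate, with distinct critical values. Such data exist with $\Theta=\Id$ and $\rho$ a small perturbation of $|z|^2$.

Suppose that $\{b<\rho<b^*\}$ contains critical points. Choose a regular value $b'<b^*$ just above the lowest one, and let $\Delta$ be the stable disc of that point. Set $K=B\cup\{\rho\le b\}$. By the first paragraph, $K$ and $K\cup\Delta$ are polynomially convex. Moreover $\dim_\R\Delta\le\dim_\C Y<n$. Lemma \ref{lem:pull}, applied to $\Theta(K)$ and $\Theta(\Delta)$, gives an automorphism $\widetilde\Theta$, as close to $\Theta$ on $K$ as desired, with $\widetilde\Theta(K\cup\Delta)\subset s\B$. Apply Proposition \ref{prop:handle} with $U=Y\cap\widetilde\Theta^{-1}(s\B)$. The data $\widetilde\Theta,\tilde\rho,\tilde b,\chi(b^*)$ again satisfy \eqref{eq:data}, with one critical point fewer between the two levels.

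After finitely many steps there are no critical values in $[b,b^*]$, and $\Theta$ is still as close to the identity on $B$ as desired. A cut-off gradient flow of $\rho$ then gives a diffeomorphism $\sigma$, fixed on $Y\cap B$, that maps $\{\rho\le b^*\}$ into $\{\rho\le b\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fol}]
Choose radii $0<r_0<r_1<\cdots$ tending to $1$. Set $B_j=r_j\overline\B$ and $E_j=\{|f|\le j\}$. The complement of $E_j$ is unbounded, since $f$ is nonconstant. For each $i$ choose compact sets $C^i_1\subset C^i_2\subset\cdots$ whose interiors cover $Y_i$. Let $i(j)$ be a sequence in which every index occurs infinitely often.

Starting from identity maps, we construct automorphisms $\Phi_j$ of $\C^n$, diffeomorphisms $\sigma^i_j$ of $Y_i$, and compact sets $\Gamma_j\subset\mathring B_j\setminus B_{j-1}$. With $D^i_j=Y_i\cap\Phi_j^{-1}(B_j)$, they will satisfy the following conditions.
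\begin{enumerate}[\rm (i)]
\item $|\Phi_j\circ\Phi_{j-1}^{-1}-\Id|<\epsilon_j$ on $B_{j-1}$. Here $0<\epsilon_j<r_j-r_{j-1}$ may be chosen freely after step $j-1$.
\item $\Phi_j(E_j)\cap\Gamma_j=\varnothing$, and every path in $B_j\setminus\Gamma_j$ from $B_{j-1}$ to $bB_j$ has $\ggot$-length at least $1$.
\item $\sigma^i_j=\sigma^i_{j-1}$ on $(\sigma^i_{j-1})^{-1}(D^i_{j-1})$ for every $i$.
\item $\sigma^i_j(C^i_j)\subset D^i_j$ for $i=i(j)$.
\end{enumerate}

For step $j$, let $i=i(j)$ and pick $s\in(r_{j-1},r_j)$. Apply Lemma \ref{lem:engulf} to the submanifold $\Phi_{j-1}(Y_i)$, the compact set $\Phi_{j-1}(\sigma^i_{j-1}(C^i_j))$, and the radii $r_{j-1}<s$. This gives $\Theta$ and $\sigma$. Put
\[
\sigma^i_j=\Phi_{j-1}^{-1}\circ\sigma\circ\Phi_{j-1}\circ\sigma^i_{j-1},
\]
and leave the diffeomorphisms of the other submanifolds unchanged. Next apply Lemma \ref{lem:lab} with $K=s\overline\B$, $W=\mathring B_j$, and $E=\Theta(\Phi_{j-1}(E_j))$. Since $\ggot$ is comparable to the Euclidean metric on $B_j$, a large $M$ gives a set $\Gamma_j$ with the length property in (ii). The lemma also gives an automorphism $\Theta'$. If the approximations are close enough, then $\Phi_j=\Theta'\circ\Theta\circ\Phi_{j-1}$ satisfies (i)--(iv).

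By (i), the sets $\Phi_j^{-1}(B_j)$ increase. If $\epsilon_j\to0$ fast enough, then $\Phi_j$ converges on the Runge domain $\Omega=\bigcup_j\Phi_j^{-1}(B_j)$ to a biholomorphic map $\Phi:\Omega\to\B$; see \cite[\S4.4]{For}. We can also make $\Phi\circ\Phi_j^{-1}$ so close to the identity on $B_j$ that $\Phi(E_j\cap\Omega)\cap\Gamma_j=\varnothing$ for every $j$. A divergent path on which $f\circ\Phi^{-1}$ is bounded then misses $\Gamma_j$ for all large $j$. It has infinite $\ggot$-length by (ii). This proves (a).

Fix $i$. By (iii), if $\sigma^i_j(x)\in D^i_j$, then $\sigma^i_l(x)=\sigma^i_j(x)$ for all $l\ge j$. By (iv), the sequence $\sigma^i_j$ is therefore eventually constant on every compact subset of $Y_i$. Its limit is an injective local diffeomorphism with values in $\bigcup_jD^i_j=Y_i\cap\Omega$. The limit agrees with $\sigma^i_j$ on $(\sigma^i_j)^{-1}(D^i_j)$, so its image contains every $D^i_j$. This proves (b).
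\end{proof}

\begin{proof}[Proof of Theorem \ref{th:top}]
Choose a nonconstant entire function $f$ vanishing on $Y$, and apply Theorem \ref{th:fol} with all $Y_i$ equal to $Y$. The domain $Y'=Y\cap\Omega$ is an increasing union of $\Ocal(Y)$-convex compact sets, so it is Runge in $Y$. The embedding $\Phi|_{Y'}$ is proper, and it is $\ggot$-complete by (a).
\end{proof}

\section{Proof of Theorem \ref{th:approx}}\label{sec:poly}

Let $G$ be a continuous map from a compact set $\Pi$ to a Riemannian manifold. For a point $p\in\Pi$ and a closed set $E\subset\Pi$, let $d_G(p,E)$ be the infimum of the lengths of $G\circ\gamma$ over all continuous paths $\gamma$ in $\Pi$ from $p$ to $E$. If $G$ is injective and $G_\nu\to G$ uniformly, then
\begin{equation}\label{eq:lsc}
d_G(p,E)\le\liminf_{\nu\to\infty} d_{G_\nu}(p,E).
\end{equation}
Indeed, paths $G_\nu\circ\gamma_\nu$ of bounded length subconverge, after reparametrization, to a path in $G(\Pi)$, and $G^{-1}$ is continuous.

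We denote the unit disc by $\D$ and its boundary by $\T$. A holomorphic embedding of a compact set means an embedding of some neighbourhood of it. The following lemma is the main step. Its analogue for immersions is in \cite{ADFL}. A labyrinth alone gives a long embedded disc near $\overline\D\times\{0\}$, but the outer parts of that disc may run back along $\overline\D\times\{0\}$, which destroys uniform approximation. We attach fins to the disc to make such travel long.

\begin{lemma}\label{lem:disc}
There is a sequence of holomorphic embeddings $\phi^\nu:\overline\D\to\C^2$ that converges uniformly to $c\mapsto(c,0)$ and satisfies $d_{\phi^\nu}(0,\T)\to\infty$.
\end{lemma}

\begin{proof}
Use coordinates $(x,y)$ on $\C^2$, and identify $\C$ with the line $L=\{y=0\}$. Fix $0<\epsilon<1/100$ and $M>10$.

\smallskip
\emph{Step 1: the fins.} For large numbers $\omega$ and $N$, to be chosen, set
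\[
\tau(x)=\arg x+\epsilon\sin\big(\omega\max\{1-|x|,0\}\big)\in\R/2\pi\mathbb Z
\]
and, for $j=1,\ldots,N$,
\[
T_j=\{1-2\epsilon\le|x|\le1+\epsilon,\ \tau(x)=2\pi j/N\},\qquad F_j=T_j\times\epsilon\overline\D.
\]
The $T_j$ are disjoint arcs, and they are radial outside $\D$. Let $K=\overline\D\cup\bigcup_jF_j$. Its projection to $L$ equals $K\cap L$, which is a disc with finitely many radial segments attached. Both $K\cap L$ and $\bigcup_jF_j$ are polynomially convex. Hence so is $K$: points of $L\setminus K$ are separated from $K$ by polynomials in $x$, and the other points outside $K$ by polynomials of the form $yp^l$.

Let $W_0$ and $W_j$ be the $\delta$-neighbourhoods of $\overline\D$ and $F_j$ in $\C^2$. Choose $\delta<\epsilon/2$ so small that $|\tau-2\pi j/N|<\pi/N$ on $W_j$. Then $W_1,\ldots,W_N$ are disjoint. Put $W=W_0\cup W_1\cup\cdots\cup W_N$. We claim that the following holds for suitable $\omega$ and $N$.

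\begin{enumerate}
\item[$(*)$] Let $\gamma$ be a path in $W$ of length at most $M$ that does not meet $K$ after its initial point $(x_0,y_0)$. If $|x_0|\ge1-\epsilon$, then $|x-x_0|<10\epsilon$ along $\gamma$.
\end{enumerate}

Suppose that this fails. Stop $\gamma$ at the first time when $|x-x_0|=10\epsilon$ or $|x|=1-2\epsilon$. We first show that a continuous branch of $\tau$ along $\gamma$ has oscillation at least $\epsilon$. In the first case, $|x|$ changes by at most $4\epsilon$, so $\arg x$ changes by more than $3\epsilon$, and the assertion follows. In the second case, $\gamma$ crosses the annulus $1-2\epsilon\le|x|\le1-\epsilon$. If the oscillation of $\tau$ were less than $\epsilon$, then $\arg x$ would change by at least $\epsilon$ between any two consecutive extrema of the sine. The length of $\gamma$ would be at least $\frac{\epsilon}{2}(\omega\epsilon/\pi-3)$, which exceeds $M$ for large $\omega$. Fix such an $\omega$.

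It follows that, for at least $\epsilon N/2\pi-2$ different indices $j$, the path contains a point $z_j\notin K$ where $\tau=2\pi j/N$. Since $z_j\notin F_j$, we have $|y|>\epsilon$ or $|x|>1+\epsilon$ there. So $z_j$ is at distance more than $\epsilon$ from $\overline\D$, and it lies in $W_j$. Between two such points the path must enter $W_0$, which costs length at least $2(\epsilon-\delta)>\epsilon$. The total length exceeds $M$ when $N$ is large. This proves $(*)$.

\smallskip
\emph{Step 2: a long embedded disc.} Let $K'\subset W$ be a compact polynomially convex neighbourhood of $K$. Let $V\subset L$ be the $\delta'$-neighbourhood of $K\cap L$, where $\delta'<\epsilon$ is so small that $\overline V$ lies in the interior of $K'$. The set $V$ is starshaped about $0$.

Apply Lemma \ref{lem:lab} to $K'$, $W$, $E=L$, and $M$. Write $\theta=(\theta_1,\theta_2)=\Theta|_L$. If $\Theta$ is close enough to the identity on $K'$, then $\theta$ is $\epsilon$-close to the inclusion in $C^1(V)$, and $\theta^{-1}(K)\subset V$. The proper embedding $\theta$ induces a complete metric on $\C$. Let $\Omega_0$ be the open ball of radius $M$ about $0$ in this metric. Then $V\subset\Omega_0$, and $\theta(\Omega_0)\subset W$ by the choice of the labyrinth.

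Join $0$ to a given point $c\in\Omega_0$ by a path of length less than $M$. Let $c_0\in V$ be the last point of this path in $\overline\D\cup\theta^{-1}(K)$. Either the path ends at $c_0$, or $|c_0|\ge1$ and $(*)$ applies to the image of its remaining part. From $c_0$ we can move radially inwards within $V$. This shows the following for every $0<t<1$.

\begin{enumerate}
\item[$(**)$] Every $c\in\Omega_0$ is joined to $t\overline\D$ by a path in $\Omega_0$ whose image under $\theta_1$ has diameter at most $1-t+24\epsilon$.
\end{enumerate}

Let $\Omega$ be the union of $\Omega_0$ and the interiors of all Jordan curves in $\Omega_0$. This is a bounded simply connected domain. Let $R:\D\to\Omega$ be the Riemann map with $R(0)=0$ and $R'(0)>0$. Put $g=R^{-1}$ and $\phi=\theta\circ R$. By the maximum principle, $|\phi_1|\le1+2\epsilon$ and $|\phi_2|\le2\epsilon$.

\smallskip
\emph{Step 3: uniform convergence.} Let $\epsilon\to0$ and $M\to\infty$ along a sequence. We have $R'(0)\ge1$ because $\D\subset\Omega$. Also $\theta_1(0)\to0$ and $\theta_1'(0)\to1$. The Schwarz lemma shows that $R'(0)\to1$, and that $\phi_1$ and $g|_\D$ tend to the identity locally uniformly on $\D$. Let $t\to1$ so slowly that $\theta_1-g\to0$ uniformly on $t\overline\D$.

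For the paths $\gamma$ in $(**)$, the diameter of $\phi_1(g(\gamma))=\theta_1(\gamma)$ tends to $0$ uniformly in $c$. So does the diameter of $g(\gamma)$. Indeed, a continuum in $\D$ of diameter at least $\eta$ has harmonic measure bounded below in terms of $\eta$, as seen from the points of $\frac12\D$. If the diameters of $g(\gamma)$ did not tend to $0$, the two constants theorem would give a subsequence of the maps $\phi_1$ with a constant limit.

Hence $\theta_1-g\to0$ uniformly on $\Omega_0$, and also on $\Omega$ by the maximum principle. This means that $\phi_1\to\Id$ uniformly on $\D$. Finally, replace $\phi(c)$ by $\phi(rc)$, where $r\to1$ is chosen so that $R(r\D)$ contains the closed ball of radius $M-1$ about $0$. The new map is an embedding of $\overline\D$ with $d_\phi(0,\T)\ge M-1$.
\end{proof}

The functions $h_i$ may have critical points. The next lemma adapts the discs to their critical values.

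\begin{lemma}\label{lem:crit}
Let $q\not\equiv0$ be a polynomial on $\C$. Let $J\subset\T$ be either a point or a proper closed arc on which $q$ has no zeros. There are holomorphic embeddings of $\overline\D$ into $\C^2$ of the form
\[
\phi^\nu(c)=\big(c+q(c)\alpha_\nu(c),\ \beta_\nu(c)\big)
\]
such that $\alpha_\nu,\beta_\nu\to0$ uniformly on $\overline\D$ and $d_{\phi^\nu}(c,J)\to\infty$ for every $c\in\D$.
\end{lemma}

\begin{proof}
If $J=\{c_0\}$, take $\alpha_\nu=0$ and $\beta_\nu(c)=\nu^{-1}(1+e^{-\nu^2}-\bar c_0c)^{\sqrt{-1}}$. Then $\nu|\beta_\nu|$ lies between $e^{-\pi/2}$ and $e^{\pi/2}$. Along any path from a fixed $c\in\D$ to $c_0$, the function $\log\beta_\nu$ has variation at least $\nu^2-O(1)$. The assertion follows.

Now let $J$ be an arc. Choose a smooth function $\varrho\ge1$ on $\T$ that equals $1$ exactly on $J$, and let $U=\{re^{it}:0\le r<\varrho(e^{it})\}$. Then $J\subset bU$, and $U$ contains all zeros of $q$ in $\overline\D$. The Riemann map $\chi:\D\to U$ extends to a diffeomorphism of the closures. For the maps $\phi$ of Lemma \ref{lem:disc}, choose $t\to1$ with $t\phi_1(\overline\D)\subset\D$, and set
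\[
\psi=\big(\chi(t\phi_1),\phi_2\big)\circ\chi^{-1}:\overline U\to\C^2.
\]
These injective maps converge uniformly to the inclusion, and $d_\psi(\chi(0),bU)\to\infty$ because $|\chi'|$ is bounded below. By \eqref{eq:lsc}, both properties persist if we precompose with dilations close enough to the identity. So we may assume that $\psi$ is a holomorphic embedding of $\overline U$. The convergence is $C^1$ on compact subsets of $U$, so $d_\psi(c,bU)\to\infty$ for every $c\in U$.

Let $c_l$ be the zeros of $q$ in $\overline\D$ and $m_l$ their multiplicities. Near each $c_l$, the function $\psi_1$ has a local inverse that tends to the identity. Let $Q$ be the polynomial of degree less than $\sum m_l$ such that $x+Q(x)$ minus this inverse vanishes to order at least $m_l$ at $\psi_1(c_l)$, for every $l$. Then $Q\to0$. Hence $(x,y)\mapsto(x+Q(x),y)$ is eventually $2$-bi-Lipschitz on any fixed ball. Compose $\psi$ with this map. The function $\psi_1+Q(\psi_1)-c$ is divisible by $q$ near $\overline\D$. The quotient tends to $0$ uniformly on $\overline\D$, by the maximum principle on small discs about the points $c_l$.
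\end{proof}

\begin{proof}[Proof of Theorem \ref{th:approx}]
Let $\Ecal$ be the set of holomorphic embeddings $\Pi\to Z$ that are homotopic to $F$ as continuous maps. The normal bundle of $G\in\Ecal$ is $G^*(\det TZ)\otimes(\det TX)^{-1}$, so it is topologically trivial over $\Pi$. Since $\Pi$ has a basis of Stein neighbourhoods, this line bundle is holomorphically trivial near $\Pi$. The tubular neighbourhood theorem for Stein submanifolds \cite[\S3.3]{For} then gives a neighbourhood $X'$ of $\Pi$, a number $\eta>0$, and an open holomorphic embedding
\begin{equation}\label{eq:tube}
T:X'\times\eta\D\to Z,\qquad T(x,0)=G(x).
\end{equation}

Let $h$ be one of the functions $h_i$. On a relatively compact Stein neighbourhood $X_0$ of $\Pi$ it has finitely many critical values. By the Nullstellensatz and Cartan's Theorem B, there are a polynomial $q\not\equiv0$ and a holomorphic vector field $\xi$ on $X_0$ with $\xi h=q(h)$. Cover $\T$ by countably many sets $J$ as in Lemma \ref{lem:crit}, and put $E=\Pi\cap h^{-1}(J)$. As $i$ and $J$ vary, we obtain countably many compact sets $E$ that cover $\Pi\setminus P$.

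\smallskip
\emph{Claim.} Let $G\in\Ecal$, let $p\in P$, and let $E$ be one of these sets. There are $G_\nu\in\Ecal$ converging uniformly to $G$ with $d_{G_\nu}(p,E)\to\infty$.

\smallskip
Let $\mu_t$ be the local flow of $\xi$ and $\lambda_t$ that of $q(c)\,\partial/\partial c$, both in complex time. Then $h\circ\mu_t=\lambda_t\circ h$. Moreover,
\[
\lambda_t(c)=c+q(c)u(t,c),
\]
where $u$ is holomorphic, $u(0,c)=0$, and $\partial_tu(0,c)=1$. Let $\phi^\nu$ be given by Lemma \ref{lem:crit}. For large $\nu$, the implicit function theorem gives holomorphic functions $a_\nu\to0$ on $\overline\D$ with $u(a_\nu(c),c)=\alpha_\nu(c)$. With $T$ as in \eqref{eq:tube}, define
\[
G_\nu(x)=T\big(\mu_{a_\nu(h(x))}(x),\ \beta_\nu(h(x))\big).
\]
These maps are holomorphic near $\Pi$ and converge uniformly to $G$ on $\Pi$. Setting $\Lambda(T(x,w))=(h(x),w)$, we have
\begin{equation}\label{eq:key}
\Lambda\circ G_\nu=\phi^\nu\circ h.
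\end{equation}

Suppose that $G_\nu(x)=G_\nu(x')$. Since $\phi^\nu$ is injective, \eqref{eq:key} gives $h(x)=h(x')$. The two flow times are then equal, and so $x=x'$. Similarly, if $dG_\nu(v)=0$, then $dh(v)=0$ because $\phi^\nu$ is an immersion. Thus $d\mu_t(v)=0$ for $t=a_\nu(h(x))$, and $v=0$. Hence $G_\nu\in\Ecal$ for large $\nu$. The differential of $\Lambda$ is bounded by a constant $A$ near $G(\Pi)$, so \eqref{eq:key} gives
\[
d_{G_\nu}(p,E)\ge A^{-1}d_{\phi^\nu}(h(p),J)\to\infty.
\]
This proves the claim.

\smallskip
We conclude with a category argument; for such arguments in the theory of complete surfaces, see \cite{ALgen}. The closure $\overline\Ecal$ of $\Ecal$ in $C(\Pi,Z)$ is a Baire space, and its elements are holomorphic on $P$. Fix a distance function on $\Pi$, an exhaustion of $P$ by compact sets $P_j$, and a point $p$ in each component of $P$. Consider the following open subsets of $\overline\Ecal$.
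\begin{itemize}
\item For each $j$, the maps that are immersions on $P_j$ and separate all pairs of points of $\Pi$ at distance at least $1/j$. This set contains $\Ecal$.
\item For each $p$, $E$, and $j$, the interior of $\{G:d_G(p,E)>j\}$. This set is dense by the claim and \eqref{eq:lsc}.
\end{itemize}
The intersection of these countably many sets is dense in $\overline\Ecal$. Any $G$ in the intersection is injective on $\Pi$, is a holomorphic embedding on $P$, and satisfies $d_G(p,E)=\infty$ for all the chosen $p$ and $E$.

Suppose that $\gamma$ is a divergent path in $P$ and $G\circ\gamma$ has finite length. Since $G$ is a homeomorphism onto its image, $\gamma$ converges to a point of $\Pi\setminus P$. This point lies in some $E$. Joining $\gamma$ to the point $p$ in its component gives $d_G(p,E)<\infty$, a contradiction. Hence $G|_P$ is $\ggot$-complete.
\end{proof}

\end{document}
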